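\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\mathbf e}
\newcommand{\m}{\mathfrak m}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Maximal ergodic inequalities for complete contractions]{Maximal ergodic inequalities for complete contractions on noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the maximal ergodic inequality for every complete contraction on a noncommutative $L_p$-space, where $1<p<\infty$ and $p\neq2$. The operator need not be positive and need not act on any other $L_s$-space. The proof uses square function estimates and interpolation. As an application, we obtain the individual ergodic theorem for all such operators. Both results fail for $p=2$.
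\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a contraction on $L_p(\Omega)$ with $1<p<\infty$. Its ergodic averages are
$$A_n=\frac1n\sum_{m=0}^{n-1}T^m,\qquad n\geq1.$$
They converge almost everywhere as soon as $\|\sup_n|A_nf|\|_p\leq C\|f\|_p$ for all $f$. Ionescu Tulcea \cite{IT} proved this inequality for invertible isometries when $p\ne2$, Akcoglu \cite{Ak} for positive contractions, and Kan \cite{Kan} for Lamperti contractions. It can fail for contractions on $L_2$, as shown by Burkholder \cite{Bu}, and even for unitary operators \cite{AS}. For power bounded operators it can fail for every $p$ \cite{As}. This left the question whether positivity can be dropped from Akcoglu's theorem when $p\neq2$. See \cite{Kr} for background.

The noncommutative theory began with Lance \cite{La} and Yeadon \cite{Y}. Junge and Xu \cite{JX} obtained the maximal inequality for positive maps that contract both $L_1$ and $L_\infty$. For operators acting on a single $L_p$-space, Hong, Ray and Wang \cite{HRW} treated the closed convex hull of the positive Lamperti contractions; see also \cite{HLRX}. The case of all positive contractions was settled very recently in \cite{Pos}. Each of these results assumes that $T$ respects order or disjointness, or is built from operators that do.

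Here we remove assumptions of this kind and keep only a condition on the norm. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A linear map on $L_p(\M)$ is a \emph{complete contraction} if its entrywise action on $L_p(M_n(\M))$ is contractive for every $n$. The space $L_p(\M;\ell_\infty)$ is recalled in Section 2.

\begin{thm}\label{main}
Let $1<p<\infty$, $p\neq2$, and let $T$ be a complete contraction on $L_p(\M)$. Then
$$\|(A_nx)_{n\geq1}\|_{L_p(\M;\ell_\infty)}\leq C_p\|x\|_p,\qquad\forall x\in L_p(\M),$$
where $C_p$ depends only on $p$.
\end{thm}

\begin{remark}
The range of $p$ in $(1,\infty)$ is optimal: every contraction on $L_2$ is a complete contraction, so Burkholder's example applies. Our proof uses matrices in an essential way, and we make no claim about contractions that are not complete.
\end{remark}

For $1<p<2$ we prove more: for every $0<r<p$, the operators $|A_nx|^r$ have a common majorant in $L_{p/r}(\M)$ (Theorem \ref{general}). The maximal inequality has the following application.

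\begin{thm}\label{indiv}
Under the assumptions of Theorem \ref{main}, for every $x\in L_p(\M)$ the averages $A_nx$ converge bilaterally almost uniformly to their norm limit $\bar x$. That is, for each $\eta>0$ there is a projection $e$ with $\tau(1-e)<\eta$ and $\|e(A_nx-\bar x)e\|_\infty\to0$.
\end{thm}

Our proof bears some resemblance to the method of Nevo and Stein \cite{NS}, which Gao and Xu \cite{GX} carried over to operator-valued spherical means. That method combines a maximal inequality for smooth averages, square function estimates for differences, and interpolation along an analytic family. In \cite{GX} the first ingredient comes from positivity. In our setting it is the statement to be proved, and we derive it from analogues of the other two.

The analytic family is indexed by a matrix instead of a Ces\`aro order. Suppose that $X$ is a matrix over $L_p(\M)$ which is almost fixed by $T$, and let $J$ be the duality map. Then $J(X\Lambda)\Lambda^*$ is almost fixed by $T^*$ for every scalar matrix $\Lambda$. For $p<2$, analytic continuation in $\Lambda\Lambda^*$ shows that smooth spectral cutoffs of $X$ are almost fixed as well. This is a quantitative form of the mechanism behind Ando's theorem \cite{An} on contractive projections. It allows us to construct substitutes for Cuculescu's projections \cite{Cu}. The case $p>2$ follows by duality.

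Section 2 collects facts on the geometry of $L_p(\M)$. Section 3 contains the square function estimates and Section 4 the interpolation argument. Theorems \ref{main} and \ref{indiv} are proved in Sections 5 and 6, and Section 7 gives examples.

\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces}
We refer to \cite{FK,PX} for $\tau$-measurable operators and the spaces $L_s(\M)$. We work with finite rectangular matrices over $L_s(\M)$, writing $\tau$ also for $\mathrm{Tr}\otimes\tau$ and $\oplus$ for block diagonal sums. Put $|x|=(x^*x)^{1/2}$ and $\langle x,y\rangle=\mathrm{Re}\,\tau(y^*x)$. If $T$ is a complete contraction, then so are its adjoint $T^*$ for this pairing and the map $T^\#x=(T(x^*))^*$.

From now on we fix
$$1<p<2,\qquad q=\frac p{p-1},\qquad\kappa=\frac p2,\qquad\gamma=1-\kappa.$$
Exponents larger than $2$ will appear as $q$. The constants $c,C$ and those implicit in $\lesssim$ and $\approx$ depend only on $p$ and on parameters declared fixed. They never depend on the sizes of matrices.

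Let $d\nu(\mu)=c_p\mu^{\kappa-1}d\mu$ be the measure on $(0,\infty)$ for which
\begin{equation}\label{nu}
t^\kappa=\int\log(1+t/\mu)\,d\nu,\qquad\kappa t^{\kappa-1}=\int(\mu+t)^{-1}d\nu.
\end{equation}
For $0\le a\in L_\kappa$ and $z\in L_p$, multiplicativity of the Fuglede--Kadison determinant gives
\begin{equation}\label{det}
\tau\log(1+a+z^*z)=\tau\log(1+a)+\tau\log\big(1+z(1+a)^{-1}z^*\big).
\end{equation}
For fixed $1\leq s_0<s<\infty$ and operators with $\|z_\mu\|_\infty\leq1$, we have
\begin{equation}\label{Jm}
\Big\|\int_0^\infty\mu^{\kappa/s}z_\mu\frac{d\mu}\mu\Big\|_s^s\lesssim\int\|z_\mu\|_{s_0}^{s_0}\,d\nu.
\end{equation}
Indeed, the part of the integral where $\mu^{\kappa/s}\leq c\lambda$ has operator norm at most $\lambda/2$. Apply Chebyshev's inequality in $L_{s_0}$ to the rest, and then Hardy's inequality in $\lambda$. All operator functions of $\mu$ below are weakly measurable.

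\subsection{Vector-valued noncommutative $L_p$-spaces}
Following \cite{J,JX}, the norm of $(x_n)$ in $L_s(\M;\ell_\infty)$ is the infimum of $\|a\|_{2s}\sup_n\|z_n\|_\infty\|b\|_{2s}$ over all factorizations $x_n=az_nb$. It is the supremum of the norms of the finite subfamilies. By the operator Cauchy--Schwarz inequality, it is at most $\|b\|_s$ whenever
\begin{equation}\label{fact}
x_n=\int a_n(t)b_n(t)\,dt,\qquad\int a_na_n^*\,dt\leq b,\qquad\int b_n^*b_n\,dt\leq b.
\end{equation}
This applies in particular if $|x_n|\le b$ and $|x_n^*|\leq b$ for all $n$. Hence
\begin{equation}\label{lp}
\|(x_n)\|_{L_s(\M;\ell_\infty)}^s\leq\sum_n\|x_n\|_s^s.
\end{equation}

\subsection{Bregman divergences}
Put $Jx=x|x|^{p-2}\in L_q$, and define a metric by
$$\rho(x,x')=\big\|x|x|^{\kappa-1}-x'|x'|^{\kappa-1}\big\|_2.$$
The nonnegative convex functions
\begin{align*}
B_x(d)&=\tfrac1p\|x+d\|_p^p-\tfrac1p\|x\|_p^p-\langle d,Jx\rangle,\\
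B_x^*(y)&=\tfrac1q\|Jx+y\|_q^q-\tfrac1q\|Jx\|_q^q-\langle x,y\rangle
\end{align*}
are Legendre transforms of each other. They behave like the shifted $N$-functions of \cite{DE}.

\begin{lemma}\label{breg}
The following statements hold.
\begin{itemize}
\item[(i)] $B_x(x'-x)\approx B_x^*(Jx'-Jx)\approx\rho(x,x')^2$.
\item[(ii)] $B_x^*(y)\approx\||x^*|^\gamma y\|_2^2+\|y|x|^\gamma\|_2^2+\|y\|_q^q$.
\item[(iii)] $B_x(td)\lesssim\max(|t|^p,t^2)B_x(d)$ for $t\in\R$. Moreover, $B_x(d)\lesssim\|d\|_p^p$ and $B_x(|x^*|^\gamma z)\lesssim\|z\|_2^2$.
\item[(iv)] $B_{x'}(d)\lesssim B_x(d)+\rho(x,x')^2$, and the same holds for $B^*$.
\item[(v)] If $\Lambda$ is a scalar matrix with $\|\Lambda\|,\|\Lambda^{-1}\|\leq2$, then $B_x^*(y\Lambda^*)\lesssim B^*_{x\Lambda}(y)$ and $B_{x\Lambda}(d\Lambda)\lesssim B_x(d)$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i) and (ii) we may assume that all operators are selfadjoint, by passing to $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$. Two selfadjoint operators $a,b$ have a joint distribution $\pi$, given by $\pi(I\times I')=\tau(1_I(a)1_{I'}(b))$; see \cite{Co}. The three quantities in (i) are the integrals of their scalar versions against the joint distribution of $x,x'$. Each scalar version is comparable to $(s-t)^2(|s|+|t|)^{p-2}$. This proves (i).

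(ii) Let $\pi$ be the joint distribution of $a=Jx$ and $b=a+y$. Then
$$B_x^*(y)\approx\int(s-t)^2(|s|+|t|)^{q-2}d\pi,\qquad\|y|x|^\gamma\|_2^2=\int(s-t)^2|s|^{q-2}d\pi.$$
Clarkson's inequality gives $\|y\|_q^q\lesssim B_x^*(y)$. It remains to bound the integral of $|t|^q$ over $\{|t|>3|s|\}$.

For $\lambda>0$ let $e=1_{[0,\lambda/2]}(|a|)$, $e'=1_{(\lambda,\infty)}(|b|)$ and $k=b^{-1}e'$. Then $\|k\|_\infty\le1/\lambda$ and
$$ee'=(ae)(ee')k+ey(ee')k+ey(1-e)k.$$
Split $y$ at height $\lambda/4$ in the middle term. The contribution of the large part has left support of trace at most $n=\tau(1_{(\lambda/4,\infty)}(|y|))$. Cutting off this support, we get
$$\|ee'\|_2\leq\tfrac34\|ee'\|_2+\lambda^{-1}\|y(1-e)\|_2+\sqrt n.$$
So $\pi(|s|\leq\lambda/2,|t|>\lambda)\lesssim\lambda^{-2}\|y(1-e)\|_2^2+n$. Integrating against $\lambda^{q-1}d\lambda$ proves (ii).

(iii) Let $U(y)$ be the right side of (ii). We have $U(t^{p-1}y)\geq t^pU(y)$ for $0<t\leq1$, and $U(ty)\geq t^2U(y)$ for $t\geq1$. Hence the Legendre transform $U^*$ has all the properties in (iii). Since $U(cy)\leq B_x^*(y)\leq U(Cy)$, we get $B_x\approx U^*$.

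(iv) By convexity and (iii), $B_x(d+d')\lesssim B_x(d)+B_x(d')$. By (i) and the triangle inequality, $B_{x'}(d)\lesssim B_x(d+x'-x)+\rho(x,x')^2$. This gives the claim for $B$, and $B^*$ is treated in the same way.

(v) Operator monotonicity gives $|x^*|^{2\gamma}\lesssim|(x\Lambda)^*|^{2\gamma}$. Hansen's inequality \cite{Ha} gives $\Lambda^*|x|^{2\gamma}\Lambda\lesssim|x\Lambda|^{2\gamma}$. The first claim now follows from (ii), and the second by Legendre duality.
\end{proof}

For $\mu>0$ define
$$R_\mu(x)=\mu(\mu+|x|^2)^{-1},\quad H_\mu(x)=1-R_\mu(x),\quad\xi_\mu(x)=\sqrt\mu\,x(\mu+|x|^2)^{-1}.$$

\begin{lemma}\label{lip}
Fix a function $\phi$ on $[0,\infty)$ with $|\phi'(t)|\lesssim(1+t)^{-1}$. Then
\begin{align*}
\int\big\|\phi(|x|/\sqrt\mu)-\phi(|x'|/\sqrt\mu)\big\|_2^2\,d\nu&\lesssim\rho(x,x')^2,\\
\int\big\|(1+xx^*/\mu)^{1/4}(\xi_\mu(x)-\xi_\mu(x'))\big\|_2^2\,d\nu&\lesssim\rho(x,x')^2.
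\end{align*}
The first estimate applies in particular to $R_\mu$ and $H_\mu^{1/2}$.
\end{lemma}
\begin{proof}
Using joint distributions, we may replace $x,x'$ by real numbers $s,t$. The first estimate holds because the derivative of $t\mapsto\phi(t/\sqrt\mu)$ has norm $O(t^{\kappa-1})$ in $L_2(\nu)$. For the second, note that $\xi_\mu(t)=\sqrt\mu\,\mathrm{Re}(t-i\sqrt\mu)^{-1}$. So the integrand is at most $(s-t)^2\mu^{-1/2}(\mu+\max(s^2,t^2))^{-1/2}$. As $\frac12<\kappa<1$, its integral is at most $C(s-t)^2\max(|s|,|t|)^{p-2}$.
\end{proof}

\section{The dyadic ergodic averages}

Fix a complete contraction $T$ on $L_p(\M)$. Write $M_k=A_{2^k}$ and $\Delta_k=I-T^{2^k}$ for $k\geq0$. Then
\begin{equation}\label{alg}
M_k-M_{k+1}=\tfrac12\Delta_kM_k,\quad2\Delta_k=\Delta_k^2+\Delta_{k+1},\quad2^k\Delta_mM_k=2^m\Delta_kM_m.
\end{equation}
For $k\le l$ we also have $M_l=SM_k$, where $S$ is an average of powers $T^n$ with $n<2^l$.

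For a complete contraction $S$, put $\delta_S(x)=\langle x-Sx,Jx\rangle$. This is affine in $S$, and the definitions give
\begin{equation}\label{def}
B_x(Sx-x)\leq\delta_S(x),\qquad B_x^*(S^*Jx-Jx)\leq\delta_S(x).
\end{equation}
By Young's inequality and Lemma \ref{breg}, for every $\eta>0$,
\begin{equation}\label{young}
|\langle d-Sd,Jx\rangle|\leq\min\big\{\eta B_x(d)+C_\eta\delta_S(x),\ C_\eta B_x(d)+\eta\delta_S(x)\big\}.
\end{equation}
Moreover, $B_x(S(x+d)-x)\leq B_x(d)+\delta_S(x)+\langle d-Sd,Jx\rangle$. This inequality and its dual version yield
\begin{equation}\label{contr}
B_x(Sd)\lesssim B_x(d)+\delta_S(x),\qquad B_x^*(S^*y)\lesssim B_x^*(y)+\delta_S(x).
\end{equation}

We measure the failure of invariance at the scale $2^k$ by the energy
$$E_k(x)=\sup_{m\geq0}2^{-|m-k|/4}B_x\big(2^{(k-m)_+}\Delta_mx\big).$$

\begin{lemma}\label{energy}
The following statements hold.
\begin{itemize}
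\item[(i)] $E_{k-j}(x)\leq2^{-j/4}E_k(x)$ for $0\le j\le k$, and $E_k(x\oplus x')\leq E_k(x)+E_k(x')$. For $\Lambda$ as in Lemma \ref{breg}, $E_k(x\Lambda)\lesssim E_k(x)$.
\item[(ii)] $\delta_{T^n}(x)\lesssim(2^{-k}n)^{1/4}E_k(x)$ for all $n\geq0$.
\item[(iii)] $E_k(x+M_kd)+B_x(M_kd)\lesssim E_k(x)+B_x(d)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from $B_x(td)\leq tB_x(d)$ for $0\le t\leq1$ and from Lemma \ref{breg} (v).

(ii) Write $\delta_m=\delta_{T^{2^m}}(x)$. For every $m$ we have $B_x(\Delta_mx)\leq2^{(m-k)/4}E_k(x)$. We now use a discrete version of Kato's argument for fractional powers \cite{Ka}. By \eqref{alg} and \eqref{young},
$$2\delta_m-\delta_{m+1}=\langle\Delta_m^2x,Jx\rangle\leq CB_x(\Delta_mx)+\tfrac12\delta_m.$$
Thus $\delta_m\leq C2^{(m-k)/4}E_k(x)+\frac23\delta_{m+1}$. Since $(\delta_m)$ is bounded, iteration proves (ii) for $n=2^m$. Next, \eqref{def} and \eqref{young} give
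$$\delta_{SS'}(x)=\delta_S(x)+\delta_{S'}(x)-\langle(I-S)(I-S')x,Jx\rangle\leq\tfrac98\delta_S(x)+C\delta_{S'}(x).$$
So $a_m=\max_{n<2^m}\delta_{T^n}(x)$ satisfies $a_0=0$ and $a_{m+1}\leq\frac98a_m+C\delta_m$. As $\frac98<2^{1/4}$, (ii) follows.

(iii) The bound for $B_x(M_kd)$ follows from \eqref{contr} and (ii). By \eqref{alg}, $2^{(k-m)_+}\Delta_mM_k$ is a difference of two averages of powers $T^n$ with $n<2^{\max(m,k)+1}$. Hence
$$B_x\big(2^{(k-m)_+}\Delta_mM_kd\big)\lesssim B_x(d)+2^{(m-k)_+/4}E_k(x).$$
Now move the base point from $x$ to $x+M_kd$ by Lemma \ref{breg} (iv).
\end{proof}

Fix $K\geq0$. We consider two kinds of sequences $(v_k)_{k\ge0}$ with $v_k=0$ for $k>K$, and attach a number $N$ to each.
\begin{itemize}
\item[(A)] $v_k=M_kx$ for $k\leq K$, and $N=\|x\|_p^p$.
\item[(B)] $v_k=\sum_{l=k}^KM_lg_l$, where the elements $g_l\in L_p(\M)$ satisfy
\begin{equation}\label{g}
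\Big|\sum_{l=0}^K\langle g_l,z_l\rangle\Big|\leq\|(z_l)\|_{L_q(\M;\ell_\infty)}\quad\text{for all }(z_l).
\end{equation}
Here $N=1+\m$, where $\m$ is the infimum of $\|b\|_q$ over all $b$ with $|v_k|^{p-1}\leq b$ and $|v_k^*|^{p-1}\leq b$ for every $k$.
\end{itemize}
Case (B) will be used for the duality argument. In that case \eqref{lp} gives $\sum_l\|g_l\|_p^p\leq1$. The following is our square function estimate.

\begin{prop}\label{square}
In both cases, for every increasing sequence $(l_j)$ of nonnegative integers,
$$\sum_kE_k(v_k)+\sum_j\rho(v_{l_j},v_{l_{j+1}})^2\lesssim N.$$
In particular $\|v_k\|_p^p=\rho(v_k,0)^2\lesssim N$ for all $k$.
\end{prop}
\begin{proof}
(A) Let $u_k=M_kx$ and $a_k=\|u_k\|_p^p-\|u_{k+1}\|_p^p\ge0$, so that $\sum a_k\leq N$. Since $u_{k+1}$ is the midpoint of $u_k$ and $T^{2^k}u_k$,
$$B_{u_{k+1}}(u_k-u_{k+1})+B_{u_{k+1}}(u_{k+1}-u_k)\leq\tfrac2pa_k.$$
Hence $\rho(u_k,u_{k+1})^2\lesssim a_k$, and
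$$\delta_{T^{2^k}}(u_k)=2B_{u_k}(u_{k+1}-u_k)+\tfrac2pa_k\lesssim a_k.$$
By \eqref{contr}, $B_{u_m}(\Delta_mu_k)\lesssim a_m+\rho(u_k,u_m)^2$ for all $k,m$. For $m\leq k$ we have $2^{k-m}\Delta_mu_k=\Delta_ku_m$. Therefore
$$E_k(u_k)\lesssim\sum_m2^{-|m-k|/4}\big(a_k+a_m+\rho(u_k,u_m)^2\big).$$
By the triangle and Cauchy--Schwarz inequalities, the sum over $k$ is $O(N)$.

For $k<l$ write $u_l=Su_k$ as above. Then
$$B_{u_l}(u_k-u_l)=\tfrac1p\big(\|u_k\|_p^p-\|u_l\|_p^p\big)-\delta_S(u_l)-\langle(I-S)(u_k-u_l),Ju_l\rangle.$$
By \eqref{young}, $\rho(u_k,u_l)^2\lesssim\|u_k\|_p^p-\|u_l\|_p^p+E_l(u_l)$. Sum this along $(l_j)$. The final jump to $0$ contributes at most $N$.

(B) We can write $v_k=v_{k+j}+M_kd$ with $\|d\|_p\leq\sum_{k\leq l<k+j}\|g_l\|_p$. By Lemma \ref{energy},
$$E_k(v_k)\leq C2^{-j/4}E_{k+j}(v_{k+j})+C_j\sum_{k\leq l<k+j}\|g_l\|_p^p.$$
Taking $j$ large and summing gives $\sum_kE_k(v_k)\lesssim1$. For any choice of indices $k(l)\geq l$, we deduce from \eqref{young} and \eqref{g} that
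$$\Big|\sum_l\langle M_lg_l,Jv_{k(l)}\rangle\Big|\leq\m+C\sum_l\big(\|g_l\|_p^p+2^{(l-k(l))/4}E_{k(l)}(v_{k(l)})\big)\lesssim N.$$
With $k(l)=l$, convexity gives $\|v_0\|_p^p\lesssim N$. Finally, we may assume that $(l_j)$ runs from $0$ to $K+1$. Let $k(l)$ be its first term larger than $l$. Then
$$\sum_jB_{v_{l_{j+1}}}(v_{l_j}-v_{l_{j+1}})=\tfrac1p\|v_0\|_p^p-\sum_l\langle M_lg_l,Jv_{k(l)}\rangle\lesssim N,$$
which completes the proof.
\end{proof}

\section{Spectral cutoffs}

In this section $0<\theta\leq\frac12$, and the dependence on $\theta$ is always displayed. Choose a smooth function $0\leq\chi\leq1$, supported in $[\theta,2]$, with $\chi=1$ on $[2\theta,1]$ and $|\chi^{(n)}|\leq C_n\theta^{-n}$.

A \emph{state} is a matrix $X=w\oplus v\oplus G$, where $w,v\in L_p(\M)$ and $G$ is a square matrix over $L_p(\M)$. Let $\e=(1,0,\dots,0)$ be a scalar row of the appropriate length. Put
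$$h_\mu=R_\mu(G)\,\e^*H_\mu(v)\,\e\,R_\mu(G),\qquad f_\mu=\e\,R_\mu(G)\chi(h_\mu).$$
Since $\mu\partial_\mu R_\mu=R_\mu-R_\mu^2$, we have $\|(\mu\partial_\mu)^nh_\mu\|_\infty\leq C_n$. By Fourier inversion, $\|\mu\partial_\mu f_\mu\|_\infty\leq\theta^{-C}$. Let $e_w$ be the spectral measure of $|w|^2$, and define the row
$$y(X)=\sum_{n\in\Z}Jw\int_{I_n}de_w(\mu)\,f_\mu,\qquad I_n=[2^n,2^{n+1}).$$
By summation by parts, each integral exists as an $L_2$-limit of Riemann--Stieltjes sums and has operator norm at most $\theta^{-C}$. The series converges in $L_q$ by \eqref{Jm}.

For a row $y$, put
$$U_w(y)=\||w^*|^\gamma y\|_2^2+\|y\|_q^q\approx B^*_{(0\ \,w)}\big((y\ \,0)\big).$$
By Lemma \ref{breg} (iv) and \eqref{contr},
\begin{equation}\label{U}
U_{w'}(y)\lesssim U_w(y)+\rho(w,w')^2,\qquad U_w(S^*y)\lesssim U_w(y)+\delta_S(w).
\end{equation}
The next proposition shows that $y(X)$ inherits almost invariance from $X$.

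\begin{prop}\label{interp}
Let $X=w\oplus v\oplus G$ and $X'=w'\oplus v'\oplus G'$ be states of the same size. Put $\omega=\rho(X,X')^2+E_k(X)+E_k(X')$. Then for $1\leq j\leq k$,
$$U_w\Big(\theta^Cj^4(I-M_{k-j}^*)\big(y(X)-y(X')\big)\Big)\leq\omega.$$
\end{prop}
\begin{proof}
We may assume $\omega>0$. Let $S=M_{k-j}$ and consider the norm
$$\tn y=\max\big\{\omega^{-1/2}\||w^*|^\gamma y\|_2,\ \omega^{-1/q}\|y\|_q\big\}.$$
By \eqref{U}, $\tn{S^*y}\lesssim\tn y$, and replacing $w$ by $w'$ changes this norm by a bounded factor.

Let $F$ be an expression in scalar matrices and one variable $R$, which stands for a positive contraction. Put
$$y_F(X)=\int\mu^{-1/2}\xi_\mu(w)\,\e\,F(R_\mu(X))\,d\nu$$
and $\mathcal D(F)=\tn{(I-S^*)(y_F(X)-y_F(X'))}$.

\smallskip\noindent\emph{Step 1: a bound without decay.} Suppose that $\|F(R)\|_\infty\leq1$ and $\|F(R)-F(R')\|_2\leq\|R-R'\|_2$ for all $R,R'$. We claim that $\mathcal D(F)\lesssim1$. We have
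$$y_F(X)-y_F(X')=c_p\int\mu^{\kappa/q}z_\mu\frac{d\mu}\mu,$$
where $z_\mu=\xi_\mu(w)\e F(R_\mu(X))-\xi_\mu(w')\e F(R_\mu(X'))$. Clearly $\|z_\mu\|_\infty\leq1$, and Lemma \ref{lip} gives
$$\int\|(1+ww^*/\mu)^{1/4}z_\mu\|_2^2\,d\nu\lesssim\omega.$$
So \eqref{Jm} controls the $L_q$-norm. For the weighted norm, write
$$\mu^{\kappa/q}|w^*|^\gamma=\mu^{\kappa/2}\phi(ww^*/\mu)(1+ww^*/\mu)^{1/4},\qquad\phi(t)=t^{\gamma/2}(1+t)^{-1/4}.$$
Since $\int_0^\infty\phi^2\,dt/t<\infty$, the Cauchy--Schwarz inequality proves the claim.

\smallskip\noindent\emph{Step 2: the analytic family.} If $\Lambda$ is an invertible scalar matrix and $\sigma=1-(\Lambda\Lambda^*)^{-1}$, then \eqref{nu} gives, for every matrix $W$,
\begin{equation}\label{family}
\kappa J(W\Lambda)\Lambda^*=\int\mu^{-1/2}\xi_\mu(W)\big(1-\sigma R_\mu(W)\big)^{-1}d\nu.
\end{equation}
The right side makes sense, and is analytic, for all complex matrices $\sigma$ with $\|\sigma\|<\frac12$. Let $Y_\sigma$ be its first row when $W$ is the direct sum of $n$ copies of $X$. Define $Y'_\sigma$ from $X'$ in the same way, and put $Z_\sigma=(I-S^*)(Y_\sigma-Y_\sigma')$.

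The argument of Step 1 gives $\tn{Z_\sigma}\lesssim n$. If $\sigma$ is selfadjoint, take $\Lambda=(1-\sigma)^{-1/2}$. Lemma \ref{breg} (ii), (v), inequality \eqref{def} and Lemma \ref{energy} give
$$U_w\big((I-S^*)Y_\sigma\big)\lesssim B_W^*\big((I-S^*)J(W\Lambda)\Lambda^*\big)\lesssim\delta_S(W\Lambda)\lesssim n2^{-j/4}\omega.$$
The same holds for $X'$. So $\tn{Z_\sigma}\lesssim n2^{-j/(4q)}$ when $\sigma$ is selfadjoint.

Now let $\sigma=\sigma'+i\sigma''$ be any contraction, with $\sigma',\sigma''$ selfadjoint. Apply the two constants theorem to $z\mapsto Z_{(\sigma'+z\sigma'')/8}$ on the half disc $\{|z|\leq2,\ \mathrm{Im}\,z\geq0\}$. At $z=i$ it gives
$$\tn{Z_{\sigma/8}}\lesssim n2^{-cj}.$$
Take for $\sigma$ the block matrix with scalar contractions $\sigma_1,\dots,\sigma_{n-1}$ just above the diagonal and zeros elsewhere. The last block of $Y_{\sigma/8}$ is then $8^{1-n}y_F(X)$ with $F=\sigma_1R\cdots\sigma_{n-1}R$. Multiplying on the right by one more scalar contraction $\sigma_n$, we conclude that
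\begin{equation}\label{words}
\mathcal D(\sigma_1R\sigma_2R\cdots R\sigma_n)\leq C^n2^{-cj}.
\end{equation}

\smallskip\noindent\emph{Step 3: exponentials.} Let
\begin{equation}\label{exp}
F=F_0e^{is_1K_1}F_1\cdots e^{is_mK_m}F_m,\qquad s\in\R^m.
\end{equation}
Here $m$ is bounded, the $K_l$ are selfadjoint, and each $F_l$ and $K_l$ is a sum of a bounded number of words of bounded length as in \eqref{words}. Step 1 gives $\mathcal D(F)\lesssim1+|s|$. Expanding the exponentials and using \eqref{words} gives $\mathcal D(F)\lesssim e^{C|s|}2^{-cj}$. Use the second bound when $|s|$ is less than a small multiple of $j$, and the first otherwise. We obtain
$$\mathcal D(F)\lesssim(1+|s|)^5j^{-4}.$$

\smallskip\noindent\emph{Step 4: conclusion.} If $\zeta\in C_c^\infty(\R)$ and $\zeta(0)=1$, then every smooth $\varphi$ satisfies $\varphi(0)=\int_{-\infty}^0\frac{s^8}{8!}(\zeta\varphi)^{(9)}(s)\,ds$. Apply this in the variable $\log\mu$. By Leibniz' rule, there are fixed $\psi_0,\dots,\psi_9\in C_c^7(0,\infty)$ with
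$$f_\lambda=\sum_{l=0}^9\int\psi_l(\lambda/\mu)(\mu\partial_\mu)^lf_\mu\frac{d\mu}\mu.$$
Hence, for fixed $\phi_0,\dots,\phi_9\in C_c^7(0,1)$,
$$y(X)=\sum_{l=0}^9\int\mu^{-1/2}\xi_\mu(w)\,\phi_l(R_\mu(w))\,(\mu\partial_\mu)^lf_\mu\,d\nu.$$
The operators $R_\mu(w)$, $R_\mu(G)$, $h_\mu$ and their derivatives under $\mu\partial_\mu$, padded with zeros, are sums of words in $R_\mu(X)$. Apply Fourier inversion to $\phi_l$ and $\chi$, and Duhamel's formula to the derivatives of $e^{ish_\mu}$. This writes $y(X)$ as an integral of rows $y_F(X)$ with $F$ of the form \eqref{exp}. The measure does not depend on $X$, and its total variation integrates $(1+|s|)^5$ to at most $\theta^{-C}$. Step 3 finishes the proof.
\end{proof}

Put $P_\mu(G)=\e R_\mu(G)\e^*$. These positive contractions will play the role of Cuculescu's projections. We make them decrease by adding rows to $G$.

\begin{lemma}\label{gain}
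Let $X=w\oplus v\oplus G$ be a state, let $Z$ be a row over $L_p(\M)$, and put $G'=\left(\begin{smallmatrix}G&0\\Z&w\end{smallmatrix}\right)$. Define
$$\Phi=\|(Z\ \,w)\|_p^p-\|w\|_p^p,\qquad\Gamma=\int\tau\big(H_\mu(v)(P_\mu(G)-P_\mu(G'))\big)d\nu.$$
\begin{itemize}
\item[(i)] $P_\mu(G')\leq P_\mu(G)$ and $\int\tau(P_\mu(G)-P_\mu(G'))\,d\nu\leq\Phi$.
\item[(ii)] For all $\alpha>1$ and $\eta>0$,
$$\langle Z,y(X)\rangle\leq\||w^*|^\gamma y(X)\|_2\big(C_{\alpha,\eta}\theta^{-\alpha}\Gamma+\eta\Phi\big)^{1/2}+\theta^{-C}\Phi.$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $R=R_\mu(G)$ and $c_\mu=Z^*(\mu+ww^*)^{-1}Z$. By \eqref{nu} and \eqref{det}, $\Phi=\int\tau\log(1+c_\mu)\,d\nu$. By the Schur complement formula, the upper left block of $R_\mu(G')$ is $(R^{-1}+c_\mu)^{-1}$. For $c\geq0$,
$$R-(R^{-1}+c)^{-1}=Rc^{1/2}(1+c^{1/2}Rc^{1/2})^{-1}c^{1/2}R.$$
This operator is positive and increasing in $c$. Its trace is at most $\tau(c(1+c)^{-1})\leq\tau\log(1+c)$, which proves (i). It dominates $\frac12RcR$ when $c\leq1$.

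(ii) Let $y=y(X)$, $y_n=1_{I_n}(ww^*)y$ and $Z_n=1_{I_n}(ww^*)Z$. Put
$$Z_n'=Z_n1_{[0,2^n]}(|Z_n|^2),\qquad c'_n=2^{-n-2}|Z_n'|^2\le1.$$
For $m\geq n$ and $\mu\in I_m$ we have $c_\mu\geq2^{-m-2}|Z_n|^2$. In particular $c_\mu\geq c_n'$ on $I_n$. If $\bar h_n$ denotes the mean of $h_\mu$ over $I_n$, it follows that
\begin{equation}\label{lower}
\sum_n2^{n\kappa}\tau(c_n'\bar h_n)\lesssim\Gamma,\qquad\sum_n2^{n\kappa}\tau(c_n')\lesssim\Phi.
\end{equation}

For a smooth function on $[1,2]$, an integer $l\ge1$ and $0<t\leq1$, Taylor's formula gives $\|\varphi\|_\infty\leq C_l(t^{-1}\|\varphi\|_1+t^l\|\varphi^{(l)}\|_\infty)$. Apply this to the quadratic forms of $h_\mu$, with $l\geq1/(\alpha-1)$ and $t^l$ a small multiple of $\eta\theta$. We get
$$1_{[\theta,1]}(h_\mu)\leq\theta^{-1}h_\mu\leq C_{\alpha,\eta}\theta^{-\alpha}\bar h_n+\eta,\qquad\mu\in I_n.$$
Since $f_\mu=f_\mu1_{[\theta,1]}(h_\mu)$, the Cauchy--Schwarz inequality for the Riemann--Stieltjes sums defining $y_n$ yields
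$$\langle Z_n',y_n\rangle\leq\|y_n\|_2\,\tau\big(|Z_n'|^2(C_{\alpha,\eta}\theta^{-\alpha}\bar h_n+\eta)\big)^{1/2}.$$
Now $\sum_n2^{n\gamma}\|y_n\|_2^2\leq\||w^*|^\gamma y\|_2^2$. By \eqref{lower}, the sum over $n$ is bounded by the first term in (ii), after rescaling $\eta$.

For the remaining part, $\|y_n\|_\infty\leq\theta^{-C}2^{n(\kappa-1/2)}$ and
$$\|Z_n-Z_n'\|_1\lesssim\sum_{m\geq n}2^{m/2}\tau\big(1_{(2^m,\infty)}(|Z_n|^2)\big)\lesssim\sum_{m\geq n}2^{m/2}\inf_{\mu\in I_m}\tau\log(1+c_\mu).$$
As $\kappa>\frac12$, we obtain $\sum_n|\langle Z_n-Z_n',y_n\rangle|\leq\theta^{-C}\Phi$.
\end{proof}

\section{Proof of Theorem \ref{main}}

For exponents below $2$ we prove the following stronger estimate.

\begin{thm}\label{general}
Let $1<p<2$ and $0<r<p$, and let $T$ be a complete contraction on $L_p(\M)$. For every $x\in L_p(\M)$ there is $b\in L_{p/r}(\M)$ such that
$$|A_nx|^r\leq b\quad\text{for all }n\geq1,\qquad\|b\|_{p/r}\leq C_{p,r}\|x\|_p^r.$$
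\end{thm}

Fix a nonzero $\psi\in C_c^\infty(1,2)$ with $0\leq\psi\leq1$, and write $\psi_\mu(v)=\psi(|v|^2/\mu)$. We say that a set $\mathcal V\subset L_p(\M)$ is of \emph{type} $(s,N)$ if, for every $0<\theta\leq\frac12$, there are projections $(Q_\mu)_{\mu>0}$ with
$$\sup_{v\in\mathcal V}\|\psi_\mu(v)Q_\mu\|_\infty^2\lesssim\theta\log(1/\theta),\qquad\int\tau(1-Q_\mu)\,d\nu\lesssim\theta^{-s}N.$$
We need three lemmas. The first assembles projections into a majorant, in the manner of \cite{JX,Di}.

\begin{lemma}\label{major}
Fix $s\ge1$ and $0<r<p/s$. If $\mathcal V$ is of type $(s,N)$, there is $b$ with $\|b\|_{p/r}^{p/r}\lesssim N$ and $|v|^r\leq b$ for all $v\in\mathcal V$.
\end{lemma}
\begin{proof}
Let $Q^0_\mu=1$, and let $Q_\mu^n$ be the meet of the projections for $\theta=2^{-1},\dots,2^{-n}$. Then $\psi_\mu(v)=\sum_{n\geq1}\psi_\mu(v)(Q_\mu^{n-1}-Q_\mu^n)$. By the Cauchy--Schwarz inequality,
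$$\psi_\mu(v)^2\lesssim\sum_{n\geq1}n^32^{-n}(1-Q_\mu^n).$$
Since $|v|^r=c\int\psi_\mu(v)^2\mu^{r/2}d\mu/\mu$, we get $|v|^r\lesssim\sum_nn^32^{-n}b_n$, where $b_n=\int(1-Q_\mu^n)\mu^{r/2}d\mu/\mu$. By \eqref{Jm}, $\|b_n\|_{p/r}\lesssim(2^{ns}N)^{r/p}$. So the series converges.
\end{proof}

\begin{lemma}\label{barrier}
Fix $1<\alpha<2$. The set $\{v_k\}$ is of type $(\alpha,N)$ in case {\rm(A)}, and of type $(\alpha p,N)$ in case {\rm(B)}. The constants do not depend on $K$.
\end{lemma}
\begin{proof}
Let $\epsilon=\theta^{C_0}$ and $D=\lceil C_0\log(1/\theta)\rceil$, where $C_0$ is a large constant. Put $k_i=K-iD$ and $u_i=v_{k_i}$ whenever $k_i\ge0$. The index $i$ runs over the integers $i\geq0$ with $k_{i+2}\geq0$.

\smallskip\noindent\emph{Step 1: construction.} Let $G_0$ be the $1\times1$ zero matrix, and suppose that $G_i$ has been defined. For $\frac12\leq t\leq1/\theta$, put $w=\sqrt t\,u_i$ and
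\begin{gather*}
y_i^t=y(w\oplus u_i\oplus G_i),\\
\beta_i(t)=\||w^*|^\gamma y_i^t\|_2^2,\qquad r_i(t)=\||w^*|^\gamma(I-M_{k_{i+1}}^*)y_i^t\|_2^2.
\end{gather*}
Among the $t$ with $r_i(t)\leq\beta_i(t)/4$, choose $t_i$ such that $\beta_i:=\beta_i(t_i)$ is at least half the supremum of $\beta_i(t)$. Put $y_i=y_i^{t_i}$. If there is no such $t$, put $t_i=1$, $y_i=0$ and $\beta_i=0$. In either case,
\begin{equation}\label{select}
\beta_i(t)\leq2\beta_i+4r_i(t)\quad\text{for all }t\in[\tfrac12,1/\theta].
\end{equation}
Define
$$w_i=\sqrt{t_i}\,u_i,\qquad Z_i=\epsilon M_{k_{i+1}}\big(|w_i^*|^{2\gamma}y_i\big),\qquad G_{i+1}=\begin{pmatrix}G_i&0\\Z_i&w_i\end{pmatrix}.$$
Let $\Phi_i,\Gamma_i$ be the quantities of Lemma \ref{gain} for the state $w_i\oplus u_i\oplus G_i$ and the row $Z_i$. Put $\Sigma=\epsilon^2\sum_i\beta_i$.

By the choice of $D$, we have $E_{k_{i+1}}(w_i)\leq E_{k_i}(u_i)$. Apply Lemma \ref{energy} (iii) at the points $(0\ \,w_i)$ and $G_i\oplus w_i$, together with Lemma \ref{breg} (iii). This gives
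\begin{align}
\Phi_i&\lesssim\epsilon^2\beta_i+E_{k_i}(u_i),\label{Phi}\\
E_{k_{i+1}}(G_{i+1})+\rho(G_i\oplus w_i,G_{i+1})^2&\lesssim\epsilon^2\beta_i+E_{k_i}(u_i)+2^{-D/4}E_{k_i}(G_i).\notag
\end{align}
Summing and using Proposition \ref{square}, we obtain
\begin{equation}\label{cost}
\sum_i\big(\Phi_i+E_{k_{i+1}}(G_{i+1})+\rho(G_i\oplus w_i,G_{i+1})^2\big)\lesssim\Sigma+N.
\end{equation}

The choice of $t_i$ ensures that $\langle Z_i,y_i\rangle\geq\epsilon\beta_i/2$. Multiplying Lemma \ref{gain} (ii) by $\epsilon$, we find
$$\epsilon^2\beta_i\lesssim C_{\alpha,\eta}\theta^{-\alpha}\Gamma_i+(\eta+\epsilon\theta^{-C})\Phi_i.$$
Take $\eta$ small and $C_0$ large. Then \eqref{Phi} yields
\begin{equation}\label{SG}
\Sigma\lesssim\theta^{-\alpha}\sum_i\Gamma_i+N.
\end{equation}

\smallskip\noindent\emph{Step 2: a potential.} Let $\Lambda$ be the scalar matrix which adds the first column to the second, and put
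$$\Psi(v,G)=\|(v\oplus G)\Lambda\|_p^p-\|G\|_p^p,\qquad(v\oplus G)\Lambda=\begin{pmatrix}v&v\e\\0&G\end{pmatrix}.$$
By \eqref{nu} and two applications of \eqref{det},
$$\Psi(v,G)=\|v\|_p^p+\int\tau\log\big(1+H_\mu(v)^{1/2}P_\mu(G)H_\mu(v)^{1/2}\big)d\nu.$$
Thus $0\leq\Psi(v,G)\lesssim\|v\|_p^p$. The function $\log(1+t)-t/2$ increases on $[0,1]$, and $H_\mu(v)\leq2H_\mu(v')+2|H_\mu(v)^{1/2}-H_\mu(v')^{1/2}|^2$. So Lemma \ref{lip} gives
$$\Gamma_i\leq4\big(\Psi(u_{i+2},G_i)-\Psi(u_{i+2},G_{i+1})\big)+C\rho(u_i,u_{i+2})^2.$$
For $k_{i+2}\leq k<k_{i+1}$, let $W_k=(v_k\oplus G_i)\Lambda$. Sums over $k$ in this step run over these indices. Telescoping and convexity of $\Psi$ in $v$ give
\begin{equation}\label{tele}
\sum_i\Gamma_i\leq CN+4p\sum_k\big\langle((v_k-v_{k+1})\oplus0)\Lambda,JW_k\big\rangle.
\end{equation}
Put $a_k=E_k(v_k)+E_k(G_i)$, so that $E_k(W_k)\lesssim a_k$. Since $k<k_i-D$, \eqref{cost} shows that
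$$\sum_ka_k\lesssim N+2^{-D/4}\Sigma.$$

In case (A), \eqref{alg} gives $v_k-v_{k+1}=\sum_{m\geq k}2^{k-m-2}\Delta_m^2v_k$. By \eqref{young}, the $k$-th term in \eqref{tele} is at most
$$C\sum_{m\geq k}2^{k-m}\big(B_{v_k}(\Delta_mv_k)+\delta_{T^{2^m}}(W_k)\big)\lesssim a_k.$$
By \eqref{SG} and the choice of $D$, we get $\Sigma\lesssim\theta^{-\alpha}N$.

In case (B), $v_k-v_{k+1}=M_kg_k$. By \eqref{young}, the $k$-th term is at most $\langle g_k,z_k\rangle+C(\|g_k\|_p^p+a_k)$, where $z_k$ is the $(1,1)$ entry of $(JW_k)\Lambda^*$. We compute $z_k$ from \eqref{family} with $R=R_\mu(v_k\oplus G_i)$. The matrix $\sigma$ is supported on the first two coordinates, where $1-R$ compresses to $H_\mu(v_k)\oplus(1-P_\mu(G_i))$. Moreover,
$$(1-\sigma R)^{-1}=(1-\sigma)^{-1}-(1-\sigma R)^{-1}\sigma(1-R)(1-\sigma)^{-1},$$
and $(1-\sigma R)^{-1}=1+\sigma(R^{-1}-\sigma)^{-1}$ is uniformly bounded because $1-\sigma\geq\frac14$. Hence
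$$z_k=2Jv_k+\int\mu^{\kappa/q}\xi_\mu(v_k)\big(b_{k,\mu}H_\mu(v_k)+b'_{k,\mu}(1-P_\mu(G_i))\big)\frac{d\mu}\mu$$
with uniformly bounded operators $b_{k,\mu},b'_{k,\mu}$.

Let $P_\mu$ be the last term of the decreasing sequence $P_\mu(G_0)=1,P_\mu(G_1),\dots$. In both cases, Lemma \ref{gain} (i) and \eqref{cost} give $\int\tau(1-P_\mu)\,d\nu\lesssim\Sigma+N$. Against $\mu^{\kappa/q}d\mu/\mu$, the functions $\xi_\mu(v)\xi_\mu(v)^*$ and $H_\mu(v)^2$ integrate to constant multiples of $|v^*|^{p-1}$ and $|v|^{p-1}$. Also $(1-P_\mu(G_i))^2\leq1-P_\mu$. So \eqref{fact} and \eqref{Jm} give
$$\|(z_k)\|_{L_q(\M;\ell_\infty)}\lesssim\m+(\Sigma+N)^{1/q}.$$
By \eqref{g} and \eqref{SG}, $\Sigma\lesssim\theta^{-\alpha}(N+\Sigma^{1/q})$. Since $N\geq1$, we get $\Sigma\lesssim\theta^{-\alpha p}N$.

Put $s=\alpha$ in case (A) and $s=\alpha p$ in case (B). We have proved that
\begin{equation}\label{mass}
\Sigma+\int\tau(1-P_\mu)\,d\nu\lesssim\theta^{-s}N.
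\end{equation}

\smallskip\noindent\emph{Step 3: the errors $r_i(t)$.} Fix $t$. Let $X_l=\sqrt t\,u_l\oplus u_l\oplus G_l$, let $X_0'=0$, and for $l\geq1$ let
$$X_l'=\sqrt t\,u_{l-1}\oplus u_{l-1}\oplus(G_{l-1}\oplus w_{l-1}).$$
The row $y(X_l')$ is $y(X_{l-1})$ followed by a zero. Padding rows with zeros, we therefore have
$$y_i^t=\sum_{l\leq i}\big(y(X_l)-y(X_l')\big).$$
Put $\omega_l=\rho(X_l,X_l')^2+E_{k_l}(X_l)+E_{k_l}(X_l')$. By Proposition \ref{square}, \eqref{cost} and \eqref{mass}, $\sum_l\omega_l\leq\theta^{-C}N$. Apply Proposition \ref{interp} to each pair, with $j=k_l-k_{i+1}\geq i-l+1$. By convexity and \eqref{U},
$$r_i(t)\leq\theta^{-C}\sum_{l\leq i}(i-l+1)^{-4}\big(\omega_l+\rho(u_i,u_l)^2\big).$$
Since $\rho(u_i,u_l)^2\leq(i-l)\sum_{l<m\leq i}\omega_m$, we can sum over $i$. With \eqref{select} and \eqref{mass}, this gives
\begin{equation}\label{excess}
\sum_i\beta_i(t)\leq\theta^{-C}N\quad\text{for all }t\in[\tfrac12,1/\theta].
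\end{equation}

\smallskip\noindent\emph{Step 4: the projections.} Fix $i$. The functions $h_\mu,f_\mu$ of the state $\sqrt t\,u_i\oplus u_i\oplus G_i$ do not depend on $t$. By orthogonality of spectral projections and Fubini's theorem,
\begin{equation}\label{fub}
\int_{1/2}^{1/\theta}\beta_i(t)\frac{dt}t=\int_0^\infty\mu^\kappa\big\|1_{[\theta\mu,2\mu]}(|u_i|^2)f_\mu\big\|_2^2\frac{d\mu}\mu.
\end{equation}
Write $\psi_\lambda=\psi_\lambda(u_i)$ and $R_\mu=R_\mu(G_i)$. For $\mu\geq\lambda$ we have $\psi_\lambda^2\leq(2\mu/\lambda)H_\mu(u_i)$. Therefore
$$\|\psi_\lambda\e R_\mu(1-\chi(h_\mu))\|_\infty^2\leq4\theta\mu/\lambda.$$
Split the identity $R_\lambda=\int_\lambda^\infty R_\mu^2\,\lambda\mu^{-2}d\mu$ at $\mu=\lambda/\theta$. We obtain
$$\psi_\lambda P_\lambda\psi_\lambda\leq\psi_\lambda\e R_\lambda\e^*\psi_\lambda\leq\theta'+a_{i,\lambda},$$
where
$$\theta'=\theta+8\theta\log(1/\theta),\qquad a_{i,\lambda}=2\int_\lambda^{\lambda/\theta}\psi_\lambda f_\mu f_\mu^*\psi_\lambda\frac{\lambda\,d\mu}{\mu^2}.$$
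By \eqref{excess} and \eqref{fub}, $\sum_i\int\tau(a_{i,\lambda})\,d\nu(\lambda)\leq mN$ for some positive integer $m\leq\theta^{-C}$. Choose a residue class $\mathcal I$ of indices modulo $m$ on which this sum is at most $N$.

Let $Q_\lambda'=1_{[1/2,1]}(P_\lambda)\leq2P_\lambda$. The operators $Q_\lambda'\psi_\lambda^2Q_\lambda'$ and $\psi_\lambda Q_\lambda'\psi_\lambda$ have the same singular values. Hence
$$c_\lambda=\sum_{i\in\mathcal I}\big(Q_\lambda'\psi_\lambda(u_i)^2Q_\lambda'-2\theta'\big)_+\quad\text{satisfies}\quad\int\tau(c_\lambda)\,d\nu\leq2N.$$

The other indices are reached by a Rademacher--Menshov argument. Let $L$ be the least integer with $2^L\geq(m+3)D$, so that $L\lesssim\log(1/\theta)$. Every $k\in[0,K]$ is within distance $2^L$ of some $k'\in\{K+1\}\cup\{k_i:i\in\mathcal I\}$. The interval between them is a union of at most $2(L+1)$ dyadic intervals of length at most $2^L$. So
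$$|\psi_\lambda(v_k)-\psi_\lambda(v_{k'})|^2\leq c_\lambda':=2(L+1)\sum_{j=0}^L\sum_{l\geq0}\big|\psi_\lambda(v_{l2^j})-\psi_\lambda(v_{(l+1)2^j})\big|^2.$$
By Lemma \ref{lip} and Proposition \ref{square}, $\int\tau(c_\lambda')\,d\nu\lesssim L^2N$. Put
$$Q_\lambda=Q_\lambda'\wedge1_{[0,\theta]}(c_\lambda+c_\lambda').$$
Then $\|\psi_\lambda(v_k)Q_\lambda\|_\infty^2\lesssim\theta'$ for all $k$. By \eqref{mass} and Chebyshev's inequality,
$$\int\tau(1-Q_\lambda)\,d\nu\lesssim\theta^{-s}N+\theta^{-1}L^2N\lesssim\theta^{-s}N,$$
as required.
\end{proof}

The last lemma passes from dyadic to arbitrary $n$. For $1\leq j\leq k$ and a multiple $n\in[2^k,2^{k+1})$ of $2^{k-j}$, put $n'=n+2^{k-j}$. Let $\mathcal P_j$ be the set of all such pairs $(n,n')$, with $k\ge j$ arbitrary. If $2^k\leq l<2^{k+1}$, binary expansion writes $A_l-M_k$ as a sum of differences $A_{n'}-A_n$, with at most one pair from each $\mathcal P_j$.

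\begin{lemma}\label{short}
For $x\in L_p(\M)$ and $z\in L_q(\M)$,
\begin{align*}
\sum_{\mathcal P_j}\rho(A_{n'}x,A_nx)^2&\lesssim j^22^{-j(p-1)}\|x\|_p^p,\\
\sum_{\mathcal P_j}\|A_{n'}^*z-A_n^*z\|_q^q&\lesssim j^{2q}2^{-j(q-1)}\|z\|_q^q.
\end{align*}
\end{lemma}
\begin{proof}
We have $A_n=SM_{k-j}$ and $A_{n'}-A_n=\lambda(T^n-S)M_{k-j}$. Here $0<\lambda\leq2^{-j}$, and $S$ is an average of powers $T^m$ with $m<n$ a multiple of $2^{k-j}$.

Let $u_k=M_kx$ and $a_k=\rho(u_{k-j},u_k)^2+E_k(u_k)$. By \eqref{contr}, $B_{u_k}(T^mu_{k-j}-u_k)\lesssim a_k$ for $m<2^{k+1}$. Hence $\rho(A_nx,u_k)^2\lesssim a_k$, and Lemma \ref{breg} gives
$$\rho(A_{n'}x,A_nx)^2\lesssim2^{-jp}B_{A_nx}\big((T^n-S)u_{k-j}\big)\lesssim2^{-jp}a_k.$$
There are $2^j$ pairs for each $k$, and $\sum_ka_k\lesssim j^2\|x\|_p^p$ by Proposition \ref{square}. This proves the first estimate.

Let $z_k=M_k^*z$. Clarkson's inequality gives $\|z_k-z_{k+1}\|_q^q\leq\|z_k\|_q^q-\|z_{k+1}\|_q^q$. If $m<2^{k+1}$ is a multiple of $2^{k-j}$, its binary expansion shows that
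$$\|(I-T^{*m})z_{k-j}\|_q\leq\sum_{l=k-j}^k\|\Delta_l^*z_{k-j}\|_q\leq2(j+1)\sum_{l=k-j}^k\|z_l-z_{l+1}\|_q.$$
The second estimate follows by summation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Put
$$c_\mu=2\sum_{j\ge1}j^2\sum_{\mathcal P_j}|\psi_\mu(A_{n'}x)-\psi_\mu(A_nx)|^2.$$
Then $|\psi_\mu(A_lx)-\psi_\mu(M_kx)|^2\leq c_\mu$ for $2^k\leq l<2^{k+1}$. By Lemmas \ref{lip} and \ref{short}, $\int\tau(c_\mu)\,d\nu\lesssim\|x\|_p^p$.

Choose $1<\alpha<\min(2,p/r)$. Replace the projections $Q_\mu$ of Lemma \ref{barrier}, case (A), by $Q_\mu\wedge1_{[0,\theta]}(c_\mu)$. This shows that $\{A_lx:l<2^{K+1}\}$ is of type $(\alpha,\|x\|_p^p)$. Lemma \ref{major} provides majorants which are bounded in $L_{p/r}(\M)$ uniformly in $K$. Take for $b$ a weak limit point as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For an exponent $p<2$, apply Theorem \ref{general} with $r=1$ to $(T,x)$ and to $(T^\#,x^*)$. This gives a common majorant of all $|A_nx|$ and $|(A_nx)^*|$, and \eqref{fact} applies.

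For an exponent $q>2$, write the given operator as $T^*$, where $T$ is a complete contraction on $L_p(\M)$. Let $z\in L_q(\M)$ and $K\geq0$. By the Hahn--Banach theorem, there is a sequence $(g_l)$ satisfying \eqref{g} such that
$$\|(M_l^*z)_{l\leq K}\|_{L_q(\M;\ell_\infty)}=\sum_l\langle g_l,M_l^*z\rangle=\langle v_0,z\rangle,$$
with $(v_k)$ as in case (B).

Since $p-1<1$, we can choose $\alpha\in(1,2)$ with $\alpha(p-1)<1$. Apply Lemmas \ref{barrier} and \ref{major}, with $r=p-1$ and $s=\alpha p$, to $(T,g_l)$ and to $(T^\#,g_l^*)$. We obtain $\m^q\lesssim1+\m$. The number $\m$ is finite, so $\m\lesssim1$. Hence $\|v_0\|_p\lesssim1$, and letting $K\to\infty$ gives
$$\|(M_l^*z)_{l\geq0}\|_{L_q(\M;\ell_\infty)}\lesssim\|z\|_q.$$
Finally, by \eqref{lp} and Lemma \ref{short}, the family of differences $A_l^*z-M_k^*z$ with $2^k\leq l<2^{k+1}$ has norm at most $C\sum_jj^22^{-j/p}\|z\|_q$ in $L_q(\M;\ell_\infty)$. This completes the proof.
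\end{proof}

\section{Proof of Theorem \ref{indiv}}

In the last two sections, $p$ is again any exponent in $(1,\infty)\setminus\{2\}$.

\begin{proof}[Proof of Theorem \ref{indiv}]
We follow \cite[Section 6]{JX}. Let $L_p(\M;c_0)$ be the closure of the finitely supported sequences in $L_p(\M;\ell_\infty)$. Its elements converge to $0$ bilaterally almost uniformly \cite[Lemma 6.2]{JX}.

By the mean ergodic theorem, the elements $x=x_0+z-Tz$ with $Tx_0=x_0$ are dense in $L_p(\M)$. For such $x$ we have $A_nx-\bar x=(z-T^nz)/n$. This sequence belongs to $L_p(\M;c_0)$ by \eqref{lp}. By Theorem \ref{main}, the map $x\mapsto(A_nx-\bar x)_n$ is bounded from $L_p(\M)$ to $L_p(\M;\ell_\infty)$. So its whole range lies in $L_p(\M;c_0)$.
\end{proof}

\section{Examples}

\subsection{Semigroups}
Let $(T_t)_{t\ge0}$ be a strongly continuous semigroup of complete contractions on $L_p(\M)$. Any finite family of averages $t^{-1}\int_0^tT_sx\,ds$ is a norm limit of ergodic averages of $T_h$ as $h\to0$. Since $C_p$ does not depend on the operator, Theorem \ref{main} gives
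$$\Big\|\Big(\frac1t\int_0^tT_sx\,ds\Big)_{t>0}\Big\|_{L_p(\M;\ell_\infty)}\leq C_p\|x\|_p.$$

\subsection{Noise operators at complex times}
Let $\mathcal N=L_\infty(\Z_{m+1}^d)\overline\otimes\M$. Let $N_z$ be the Fourier multiplier with symbol $e^{-z|S|}$, where $|S|$ is the Hamming weight. It is completely contractive on $L_2(\mathcal N)$ for $\mathrm{Re}\,z\geq0$, and on $L_1(\mathcal N)$ and $\mathcal N$ for $z\geq0$. By Stein's interpolation theorem, it is completely contractive on $L_p(\mathcal N)$ when
$$|\arg z|<\tfrac\pi2\big(1-|1-\tfrac2p|\big).$$
For such $z$ and any unitaries $u,u'\in\mathcal N$, Theorem \ref{main} applies to $Tf=u(N_zf)u'$. The constant is independent of $d,m,z,u,u'$. In contrast, if $e^{-z}$ is not real, the norm of $T$ on $\mathcal N$ grows exponentially with $d$.

\subsection{Automorphisms}
Let $T$ be a trace preserving automorphism of $\M$, let $1<p<2$, and let $x\in L_p(\M)$ be selfadjoint. The theorem of Junge and Xu gives $b\in L_p(\M)$ with $-b\leq A_nx\leq b$. For noncommuting operators, such inequalities do not imply $|A_nx|\leq Cb$. Theorem \ref{general} provides a single $b$ with $|A_nx|\leq b$ for all $n$ and $\|b\|_p\leq C_p\|x\|_p$.

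\end{document}
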